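# Eigenvectors of Wigner matrices are uniformly distributed on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any fixed number of eigenvectors of a real Wigner matrix, with all their coordinates, are jointly Haar distributed up to a relative error $N^{-1/2+\varepsilon}$. This holds throughout the spectrum, at every polynomial resolution, and for events of any polynomially small probability. No smoothness or moment matching is assumed. For entries with densities of bounded variation it holds in total variation. As an application we obtain the Gumbel law for the largest entry of the whole eigenbasis, which for real matrices was known only under four-moment matching.

## 1. Results

Let $X$ be a real symmetric $N\times N$ matrix with independent entries on and above the diagonal. The off-diagonal entries are copies of a variable $\xi$ with mean $0$ and variance $1$. The diagonal entries are copies of a centered variable $\xi_0$, possibly zero. Both laws are independent of $N$ and have all moments.

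Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues and $u_1,\dots,u_N$ orthonormal eigenvectors, multiplied by independent random signs. Let $\mathcal V_n$ be the set of $N\times n$ matrices with orthonormal columns, with the Frobenius distance and the uniform probability measure $\mu$.

### Previous results

For the GOE the eigenvectors are exactly Haar distributed. For other matrices, universality has been proved for particular statistics.

- Gaussianity of finitely many coordinates is due to Knowles–Yin [KY] and Tao–Vu [TV] under moment matching, and to Bourgade–Yau [BY] and Marcinek–Yau [MY] without it.
- Bao–Bucht–Schnelli [BBS], the starting point of this paper, treat order statistics of edge eigenvectors. They obtain the Gumbel law for the largest coordinate, and a law of large numbers with a small rate for central order statistics.
- Benigni–Lopatto [BL] prove the Gumbel law for each individual eigenvector when the entries are subexponential. For smooth entry laws they also prove joint Gaussianity of $N^{1/4-\varepsilon}$ coordinates of an eigenvector, and the rate $N^{-1/2+\varepsilon}$ for boundedly many coordinates.
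- Osman [O] proves precise tail bounds and the Gumbel law at fixed energy. He also extends Jiang's Gumbel law [J] for the largest entry of the whole eigenbasis to complex Wigner matrices, and to real ones that match the GOE to four moments.

### New results

We prove universality of the law of the entire eigenvector.

**Theorem 1.** Fix $n\ge1$ and $A,D,\varepsilon>0$. For large $N$ the following holds. Let $k_1,\dots,k_n$ be any distinct indices and $U=(u_{k_1},\dots,u_{k_n})$. For every $F:\mathcal V_n\to[0,1]$ with Lipschitz constant at most $N^A$,
$$\Big|\mathbb EF(U)-\int F\,d\mu\Big|\le N^{-1/2+\varepsilon}\int F\,d\mu+N^{-D}.\tag{1}$$
If $\xi$ and $\xi_0$ have densities of bounded variation, then (1) holds for all Borel $F:\mathcal V_n\to[0,1]$. In that case the total variation distance between the law of $U$ and $\mu$ is $O(N^{-1/2+\varepsilon})$.

For discrete entries $U$ is discrete, so some continuity of $F$ is necessary.

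**Corollary 2.** For any fixed $n,A,\varepsilon$, one can couple $U$ with $V\sim\mu$ so that $|U-V|\le N^{-A}$ with probability $1-O(N^{-1/2+\varepsilon})$.

Thus, even for $\pm1$ matrices, $u_k$ agrees with $g/|g|$ to any polynomial precision with high probability, where $g$ is a standard Gaussian vector. Classical facts about $g/|g|$ then give, for example, the following for every $k=k(N)$.

- The sign pattern of $u_k$ is within $O(N^{-1/2+\varepsilon})$ of uniform on $\{\pm1\}^N$ in total variation.
- $\sqrt N\,(N\sum_iu_k(i)^4-3)$ converges in law to $\mathcal N(0,24)$.
- Let $f$ be the $\chi^2_1$ density and $z$ its upper $p$-quantile, $0<p<1$. The $\lceil pN\rceil$-th largest of the numbers $Nu_k(i)^2$ is asymptotically normal with mean $z$ and variance $N^{-1}\big(p(1-p)f(z)^{-2}-2z^2\big)$.

Because the error in (1) is relative, it also controls extremes over all eigenvectors.

**Corollary 3.** Let $O$ be a deterministic orthogonal matrix and $z_{ik}=\sqrt N(Ou_k)(i)$. Let $J\subset[N]^2$ be deterministic with $|J|\to\infty$, and put $b=2\log|J|-\log\log|J|-\log\pi$. Over $(i,k)\in J$:

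- the points $(z_{ik}^2-b)/2$ converge to a Poisson process of intensity $e^{-x}dx$;
- the points $\sqrt{2/\pi}\,|J|\,|z_{ik}|$ converge to a Poisson process of intensity $1$ on $[0,\infty)$.

The corresponding maximum and minimum also converge. In particular,
$$\mathbb P\Big(N\max_{i,k}u_k(i)^2-4\log N+\log\log N+\log2\pi\le2x\Big)\to e^{-e^{-x}},$$
$$\mathbb P\Big(\sqrt{2/\pi}\,N^{5/2}\min_{i,k}|u_k(i)|>x\Big)\to e^{-x}\qquad(x\ge0).$$

**Sharpness and scope.** The exponent $1/2$ in (1) is optimal when $\mathbb E\xi^3\ne0$ (compare [BL]). Indeed, for $v=N^{-1/2}(1,\dots,1)$ one computes $\mathbb E\langle v,X^3v\rangle=N\mathbb E\xi^3+O(1)$. A better exponent, applied to $\langle v,u_k\rangle^2$ and combined with eigenvalue rigidity [EKYY], would make this $o(N)$. Unlike [BBS] and [BL], we do not treat non-constant variance profiles.

### Method

We show that the law of $U$ is almost invariant under coordinate rotations (Section 7), and deduce (1) by the heat flow on $SO(N)$. The invariance comes from a cumulant expansion, which involves derivatives of $F(U)$ in the matrix entries. Pointwise these may be as large as $N^A$. The main point is that, in expectation, each derivative gains a factor of almost $N^{-1/2}$. Sections 4 and 5 obtain a gain $N^{-c}$ from the randomness of a small block of $X$. Section 6 upgrades it through an algebraic identity. The only random matrix input is the local semicircle law.

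## 2. Preliminaries

We write $|\cdot|$ for Euclidean and Frobenius norms and $\|\cdot\|$ for the operator norm. Constants may depend on all quantities declared fixed or bounded. Estimates are uniform in everything else, and $N$ is large.

A quantity is *negligible* if it is $O(N^{-D})$ for every $D$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Such complements can be discarded when integrating functions bounded by $(N+\|X\|)^C$. We write $a\prec b$ if, for every $\varepsilon>0$, we have $|a|\le N^\varepsilon b$ for large $N$ (w.o.p., if the quantities are random).

Fix $\delta\in(0,1/100)$ and put
$$\eta=N^{-1/2-\delta},\qquad\rho=(N\eta)^{-1}=N^{-1/2+\delta},\qquad m=\lfloor N^{1/200}\rfloor .$$
Note that $\rho\le m^{-98}$.

### Regular matrices

Call a symmetric matrix *regular* if its norm is at most $4\sqrt N$, its unit eigenvectors satisfy $\|u\|_\infty\le N^{-1/2+\varepsilon_N}$, and each interval of length $N^{-1/2}$ contains at most $N^{\varepsilon_N}$ eigenvalues.

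**Lemma 4.** There is a sequence $\varepsilon_N\to0$ such that w.o.p. $X+B$ is regular for all symmetric $B$ with $\sum|B_{ij}|\le N^{1/4}$.

*Proof.* Fix $\varepsilon>0$. By the local semicircle law and the norm bound [EKYY, Theorem 2.3 and Section 7], w.o.p. $\|X\|\le3\sqrt N$ and $|(X-z)^{-1}_{ij}|\le2N^{-1/2}$ for all $i,j$ and all $z$ with $\operatorname{Im}z=N^{-1/2+\varepsilon}$. The resolvent identity gives the bound $4N^{-1/2}$ for $X+B$. Taking imaginary parts of diagonal entries gives $u(i)^2\le4N^{\varepsilon-1}$, and at most $8N^\varepsilon$ eigenvalues per interval. Let $\varepsilon\to0$ sufficiently slowly. ∎

For a regular matrix and any $z\in\mathbb C$,
$$\sum_{l:\,|\lambda_l-z|\ge\eta/20}|\lambda_l-z|^{-1}\prec\eta^{-1}.\tag2$$

### Nonresonance

A finite family $(w_j)$ in $\mathbb R^q$ is *$(\kappa,T)$-nonresonant* if
$$\operatorname{avg}_j\sin^2(s\cdot w_j)\ge\kappa^2\min(1,|s|^2)\qquad\text{for all }|s|\le T.$$
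Let $\xi'$ be an independent copy of $\xi$ and put $\|x\|_\xi^2=\mathbb E\sin^2(x(\xi-\xi')/2)$. Then $\|\cdot\|_\xi$ is even and subadditive, and
$$\|x\|_\xi\le\min(1,|x|),\qquad\|x\|_\xi^2\ge x^2/2-Cx^4,\qquad|\mathbb Ee^{ix\xi}|^2=1-2\|x\|_\xi^2 .$$
Restricting to $C^{-1}\le|\xi-\xi'|\le C$ shows that a $(\kappa,T)$-nonresonant family satisfies
$$\operatorname{avg}_j\|s\cdot w_j\|_\xi^2\ge c\kappa^2\min(1,|s|^2)\qquad(|s|\le cT).\tag3$$
If $Z=\sum_j\xi_jv_j$, with $v_j\in\mathbb R^q$ and independent copies $\xi_j$ of $\xi$, Fourier inversion gives
$$\sup_y\mathbb Ee^{-|Z-y|^2/2b^2}\le Cb^q\int\exp\Big(-\sum_j\|s\cdot v_j\|_\xi^2-\frac{b^2|s|^2}2\Big)ds.\tag4$$

We also use *sampling*. By Hoeffding's inequality, the average of numbers in $[-b,b]$ over a uniformly random subset of size $r$ differs from the full average by $O_\prec(br^{-1/2})$. By a net argument, this holds simultaneously for the numbers $\sin^2(s\cdot w_j)/\min(|s|,a)^2$ with $0<|s|\le N^C$, provided $|w_j|,a^{-1}\le N^C$.

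In particular, suppose $(w_j)$ is $(\kappa,T)$-nonresonant with $|w_j|\le\kappa^{-1}$, $\kappa\le N^{-c}$ and $T\le N^C$. Then a random subfamily of size at least $\kappa^{-10}$ is w.o.p. $(\kappa/2,T)$-nonresonant.

For a set $\mathfrak a\subset[N]$ of bounded size, possibly empty, let $X^\circ$ denote $X$ with its $\mathfrak a\times\mathfrak a$ block set to zero. The next proof follows the net method of Rudelson–Vershynin [RV].

**Lemma 5.** Fix $q,A,\varepsilon$. Let $\Delta$ be deterministic, symmetric and supported on $\mathfrak a\times\mathfrak a$, with $|\Delta|\le m^4$. Then w.o.p., for every $N\times q$ matrix $U$ of orthonormal eigenvectors of $X'=X^\circ+\Delta$, the rows $w_j$ of $\sqrt NU$ are $(N^{-\varepsilon},N^A)$-nonresonant.

*Proof.* We may assume that $\varepsilon<1/10$ and that $X'$ is regular. Put $\tau=N^{-\varepsilon/2}$, $\kappa=\tau^2$ and $[s]_w=(\operatorname{avg}_j\sin^2(s\cdot w_j))^{1/2}$. For $|s|\le\tau$, delocalization and orthonormality give $[s]_w\ge|s|/2$.

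If the conclusion fails, take $s_*$ of minimal norm subject to $\tau\le|s_*|\le N^A$ and $[s_*]_w\le\kappa$. Choose $T\in\{\tau,2\tau,4\tau,\dots\}$ with $T\le|s_*|<2T$. Round each $w_j$ to $v_j\in h\mathbb Z^q$, where $h=\kappa/(4\sqrt qT)$. Then $|v_j|\le\tau^{-1}$ and
$$|v|^2\le2qN,\qquad[s']_v\le2\kappa,\qquad[s]_v\ge\tfrac14\min(|s|,\kappa)\quad(|s|\le T),\tag5$$
$$|X'v-v\Lambda'|\le ChN.\tag6$$
Here $s'$, with $T/2\le|s'|\le3T$, and the diagonal matrix $\Lambda'$ belong to deterministic nets of size $N^C$. Fix $T,s',\Lambda'$.

By the first two conditions in (5), the number of possible $v$ is at most
$$e^{CN}\Big(\sum_{y\in h\mathbb Z^q}e^{-|y|^2-\kappa^{-2}\sin^2(s'\cdot y)}\Big)^N\le(C\tau h^{-q})^N.$$
Indeed, $|y|$ and $\kappa^{-1}\sin(s'\cdot y)$ vary by $O(1)$ on each lattice cell. Comparison with an integral bounds the sum by $Ch^{-q}\kappa(1+|s'|^{-1})$.

Fix such a $v$. By sampling, there is a set $R$ of size $r=\lfloor N/\log N\rfloor$ with $\sum_{j\in R}\|s\cdot v_j\|_\xi^2\ge cr\min(|s|,\kappa)^2$ for $|s|\le cT$. Condition on all entries except the $X_{ij}$ with $i\notin R\cup\mathfrak a$ and $j\in R$. The rows $i\notin R\cup\mathfrak a$ of $X'v-v\Lambda'$ are then independent. For each of them, the right side of (4) with $b=h\sqrt N$ is at most $Ch^q(\log N)^{q/2}$. Since $h^{-q(r+|\mathfrak a|)}\le e^{CN}$, Markov's inequality bounds the probability of (6) by $(Ch^q(\log N)^{q/2})^N$.

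The union bound is $N^C(C\tau(\log N)^{q/2})^N$, which is negligible. ∎

We need a weak form of the gap and overcrowding estimates of [NTV, N]. We include the standard deduction.

**Lemma 6.** Fix $K\ge1$ and $A$. For $N^{-A}\le b\le1$,
$$\mathbb P\big(\exists k:\ \lambda_{k+K}-\lambda_k\le bN^{-1/2}\big)\le N^3b^K.$$

*Proof.* Given such a $k$, choose $i$ with $|u_k(i)|\ge N^{-1/2}$. The minor without index $i$ has eigenvalues $\mu_k,\dots,\mu_{k+K-1}\in[\lambda_k,\lambda_{k+K}]$. Let $V=(v_j)$ be the corresponding eigenvectors. Let $x$ and $u'$ be the $i$-th column of $X$ and the vector $u_k$, with coordinate $i$ removed. Then $u_k(i)\langle v_j,x\rangle=(\lambda_k-\mu_j)\langle v_j,u'\rangle$, so $|V^Tx|\le b$.

For fixed $i,k$, the vector $x$ is independent of $V$. Apply Lemma 5 to the minor with $\varepsilon=1/(10K)$ and frequency bound $N^{A+2}$. By (3) and (4), $\mathbb P(|V^Tx|\le b)\le CN^{1/10}b^K$. Sum over $i,k$. ∎

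## 3. Observables and weights

Let $\nabla_{ab}$ be the derivative in the direction $e_ae_b^T+e_be_a^T$. For a list $\alpha$ of $|\alpha|$ index pairs, $\nabla^\alpha$ is the corresponding product.

Fix $I\subset[N]$ of bounded size $q$. Put $\operatorname{gap}(X)=\min_{i\in I,\,l\notin I}|\lambda_i-\lambda_l|$. On $\{\operatorname{gap}>0\}$ the projections $\Pi=\sum_{i\in I}u_iu_i^T$ and $P=1-\Pi$ are smooth.

- An **observable** is a smooth function $F$ on $\{\operatorname{gap}>0\}$ that depends only on $(\Pi,X\Pi)$, with $|F|\le1$ and $|\nabla^\alpha F|\le N^{C_{|\alpha|}}$ on $\{\operatorname{gap}\ge\eta/10\}$. The constants $C_k$ are arbitrary but fixed.
- A **weight** is a smooth function $\Phi$ that vanishes on $\{\operatorname{gap}<\eta/2\}$, with $|\nabla^\alpha\Phi|\prec\rho^{|\alpha|}$ at regular matrices and $|\nabla^\alpha\Phi|\le(N+\|X\|)^{C_{|\alpha|}}$ everywhere.

The product $F\Phi$ is extended by zero to all symmetric matrices.

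For a tensor $T$ over $\mathbb R^N$, let $|T|_*$ be the $\ell^1$ norm of its coordinates in an orthonormal eigenbasis of $X$, maximized over such bases. At a regular matrix, the standard coordinates of a tensor of order $r$ are $O_\prec(N^{-r/2}|T|_*)$.

Call a tensor field **tame of size $s$** if, on $\{\operatorname{gap}\ge\eta/10\}$ and for each $k\ge0$, we have $|\nabla^kT|_*\le(N+\|X\|)^{C_k}$, and moreover $|\nabla^kT|_*\prec s\eta^{-k}$ at regular matrices. Sizes multiply under tensor products, and contraction does not increase them. Applying $\nabla$ multiplies the size by $\eta^{-1}$. The identity matrix has size $N\le\eta^{-2}$.

The fields $\Pi$ and $X\Pi$ are tame of sizes $1$ and $\eta^{-1}$. To see this, write them as contour integrals of $G(z)=(X-z)^{-1}$ and $zG(z)$. The contour is the boundary of the union of the discs of radius $\eta/20$ about the $\lambda_i$, $i\in I$, and has length $O(\eta)$. The tensor $\nabla^kG$ is a bounded sum of tensor products of $k+1$ copies of $G$, with indices permuted. Finally $|G|_*\prec\eta^{-1}$ by (2).

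It follows that contraction with $P=1-\Pi$ preserves size. Hence
$$\Gamma_{ab}=(X\Pi)_{ab}+\sum_{j,k}\nabla_{jk}(P_{aj}P_{bk})$$
is tame of size $\eta^{-1}$. Define
$$\mathcal D_{ab}\Phi=\sum_{j,k}P_{aj}P_{bk}\nabla_{jk}\Phi+\Gamma_{ab}\Phi .$$
If $\Phi$ is a weight, so are $N\Pi_{ab}\Phi$ and $\rho^{-1}\mathcal D_{ab}\Phi$. Acting on tame tensors coordinatewise, $\mathcal D$ multiplies the size by $\eta^{-1}$.

## 4. A Fourier estimate

This section is deterministic. Let $S\supset\mathfrak a$ have $m$ elements. Let $\mathcal P$ be the set of pairs $i<j$ in $S$ that are not both in $\mathfrak a$. Put
$$d=mq,\qquad\kappa=m^{-1/10000},\qquad T=m^4/\sigma,\qquad\text{where }N^{-C}\le\sigma\le N^{-2}.$$
Let $w\in\mathbb R^{S\times q}$ have $(\kappa,T)$-nonresonant rows, with
$$|w_i|\le\kappa^{-1},\qquad\|m^{-1}w^Tw-1\|\le m^{-0.49}.\tag7$$
For $t\in\mathbb R^{S\times q}$ with rows $t_i$, write
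$$t_{ij}=t_i\cdot w_j+t_j\cdot w_i,\qquad\mathcal E(t)=\sum_{\mathcal P}\|t_{ij}\|_\xi^2 .$$
The numbers $t_{ij}$ do not change when each $t_i$ is replaced by $t_i-aw_i$, with $a$ an antisymmetric $q\times q$ matrix.

**Lemma 7.** If $|t|\le m/\sigma$ and $\mathcal E(t)\le m^{1.1}$, there is an antisymmetric $a$ with $|a|\le m^2/\sigma$ and
$$\sum_i\min(1,|t_i-aw_i|^2)\le m^{0.11}.$$

*Proof.* Put $\epsilon_i^2=\operatorname{avg}_{j\in S}\|t_{ij}\|_\xi^2$, so that $\sum\epsilon_i^2\le3m^{0.1}$. By sampling and Markov's inequality, there is a $(\kappa/2,T)$-nonresonant subfamily $R\subset S$ of size $r=\lceil\kappa^{-10}\rceil$ with $\sum_R\epsilon_i\le4rm^{-0.45}$. Put $h=\sigma/m^2$.

*Integer relations among the $w_i$ pass to the $t_i$.* Suppose $k\in\mathbb Z^S$, $\sum|k_i|\le6r$ and $|\sum k_iw_i|\le3h$. Then $\sum_ik_it_{ij}=(\sum_ik_it_i)\cdot w_j+O(1/m)$. Subadditivity and (3) give
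$$\min\Big(1,\Big|\sum k_it_i\Big|\Big)\le C\kappa^{-1}\Big(\sum|k_i|\epsilon_i+m^{-1}\Big).\tag8$$

*Integer combinations are dense.* Let $|x|\le2/\kappa$. Let $Z=\sum_Rk_iw_i$, where the $k_i$ are independent and each is a sum of two independent random signs. Choose an even smooth $\psi$, supported in the unit ball, with $\hat\psi\ge0$ and $\hat\psi(0)>0$. Then $\mathbb E\psi((Z-x)/h)$ is a positive multiple of
$$\int\hat\psi(hs)\cos(s\cdot x)\prod_{i\in R}\cos^2(s\cdot w_i)\,ds .$$
On $|s|\le\kappa/2$ the integrand is nonnegative, and $|s|\le1/m$ contributes at least $cm^{-q}$. The range $\kappa/2\le|s|\le T$ is negligible by nonresonance. The range $|s|>T$ is negligible because $hT=m^2$.

So the integral is positive. Hence there is $k(x)\in\{0,\pm2\}^R$ with $|\sum k_i(x)w_i-x|\le h$.

*Linearization.* Put $H(x)=\sum k_i(x)t_i$ and $\tau=\kappa^{-12}m^{-0.45}$. By (8),
$$|H(x+y)-H(x)-H(y)|\le\tau$$
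whenever all three arguments have norm at most $2/\kappa$. We use Hyers' doubling argument. Let $a_0$ be the linear map that agrees with $H$ at the points $e_l/\kappa$, $l\le q$, and put $H_1=H-a_0$.

For $x$ in the segment $[0,e_l/\kappa]$, one of $2x$ and $2x-e_l/\kappa$ lies in the segment. The value of $H_1$ there is within $2\tau$ of $2H_1(x)$. Since $H_1$ is bounded, $|H_1|\le2\tau$ on the segment. Approximate additivity then gives $|H_1(x)|\le C\tau$ for all $|x|\le1/\kappa$.

Apply (8) to the relation between $w_i$ and $\sum_jk_j(w_i)w_j$. This gives
$$\sum_i\min(1,|t_i-a_0w_i|^2)\le C\sum_i(\kappa^{-2}\epsilon_i^2+\tau^2)\le C\kappa^{-24}m^{0.1}.$$

*Antisymmetry.* Let $a_1=a_0+a_0^T$, and note that $|a_0|\le Crm/\sigma$. We have
$$w_j\cdot a_1w_i=t_{ij}-(t_i-a_0w_i)\cdot w_j-(t_j-a_0w_j)\cdot w_i .$$
Hence $\operatorname{avg}_{i,j}\|w_j\cdot a_1w_i\|_\xi^2\le C\kappa^{-26}m^{-0.9}$. By (3) in the index $j$,
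$$\operatorname{avg}_i\min(1,|a_1w_i|^2)\le C\kappa^{-28}m^{-0.9}.$$
Nonresonance, applied to each row of $a_1$, gives $|a_1|^2\le C\kappa^{-30}m^{-0.9}$. So $a=a_0-a_1/2$ has the required properties. ∎

**Lemma 8.** Let $\beta=1-m^{-0.4}$. Then
$$\int e^{-\beta\mathcal E(t)-\sigma^2|t|^2/2}\,dt\le(2\pi/m)^{d/2}e^{m^{0.65}}.$$
The region where $\max_{i,j\in\mathfrak a}|t_{ij}|>m^{-0.09}$ contributes at most $(2\pi/m)^{d/2}e^{-m^{0.75}}$.

*Proof.* The regions $|t|>m/\sigma$ and $\mathcal E(t)>m^{1.1}$ contribute at most $N^{Cm}e^{-m^{1.1}/2}$. On the rest, drop the Gaussian factor and apply Lemma 7, rounding $a$ to a net of size $N^C$. After translation, it suffices to integrate $e^{-\beta\mathcal E}$ over
$$\Big\{t:\ \sum_i\min(1,|t_i|^2)\le2m^{0.11},\quad\max_i|t_i|\le m^3/\sigma\Big\}.$$

Put $L=\mathfrak a\cup\{i:|t_i|>m^{-0.2}\}$ and $J=S\setminus L$. Then $|L|\le3m^{0.51}$ and $|t_J|^2\le2m^{0.11}$. Choosing $L$ and integrating over $t_L$ costs a factor at most $e^{m^{0.52}}$.

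For $i,j\in J$ we have $\|t_{ij}\|_\xi^2\ge(1-m^{-0.39})t_{ij}^2/2$. Decompose $t_J=t_\parallel+t_\perp$ by projecting its columns on the column space of $w_J$. Since $w_J^Tw_J=m+O(m^{0.52})$,
$$\sum_{i<j\in J}t_{ij}^2=\sum_{i,j\in J}(t_i\cdot w_j)^2+\operatorname{tr}\big((w_J^Tt_J)^2\big)-2\sum_{i\in J}(t_i\cdot w_i)^2\ge m|t_\perp|^2-Cm^{0.63}.$$
The variable $t_\parallel$ has dimension $q^2$ and norm at most $m$. The Gaussian integral over $t_\perp$ has dimension $d-O(m^{0.51})$ and is at most $(2\pi/m)^{d/2}e^{Cm^{0.61}}$. This proves the first bound.

In the second region, some $i\in\mathfrak a$ has $|t_i|\ge m^{-0.1}$. The pairs $\{i,j\}$ with $j\in J$ have not yet been used. By (3),
$$\sum_{j\in J}\|t_{ij}\|_\xi^2\ge\frac12\sum_{j\in S}\|t_i\cdot w_j\|_\xi^2-|L|-\kappa^{-2}|t_J|^2\ge m^{0.79}.$$
This gives the second bound. ∎

## 5. Weak regularity

**Proposition 9.** Let $F$ be an observable, $\Phi$ a weight, and $c_0=10^{-4}$. Let $\Delta_0$ be symmetric and supported on $\mathfrak a\times\mathfrak a$, with $|\Delta_0|\le m^2$. For every $\alpha$ of fixed length with indices in $\mathfrak a$,
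$$\mathbb E\,\nabla^\alpha(F\Phi)(X^\circ+\Delta_0)\prec N^{-c_0|\alpha|}.$$

*Proof.* Let $\Delta$ be symmetric and supported on $\mathfrak a\times\mathfrak a$, with $|\Delta|\le1$. Put
$$X_x=X^\circ+\Delta_0+x\Delta,\qquad f(x)=\mathbb E(F\Phi)(X_x),\qquad|x|\le m^3.$$
Then $f\prec1$. By polarization it suffices to show $f^{(k)}(0)\prec m^{-0.09k}$. Fix a large $D$. We approximate $f$ within $O(N^{-D})$ by a function with only low frequencies.

**Step 1: a random block.** Enlarge $\mathfrak a$ to a set $S$ of size $m$, uniformly at random and independently of $X$. We use the notation of Section 4. Write
$$X_x=X^0+B_x,\qquad B_x=B+\Delta_0+x\Delta,$$
where the symmetric matrix $B$ consists of the entries of $X$ indexed by $\mathcal P$. At negligible cost, we condition these entries on $|B_{ij}|\le1/\kappa$. Then $|B_x|\le m^4$.

Let $U^0$ and $\Lambda$ be the eigenvector and eigenvalue matrices of $X^0$ for the indices in $I$. Let $\mathcal G$ be the following event, which is determined by $(S,X^0)$:

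1. $X^0+B'$ is regular for all symmetric $B'$ supported on $S\times S$ with $|B'|\le m^7$;
2. $\operatorname{gap}(X^0)\ge\eta/3$;
3. $w^0=\sqrt NU^0_S$ satisfies $\|m^{-1}(w^0)^Tw^0-1\|\le m^{-0.49}/2$.

Condition 1 holds w.o.p. Under it, adding such a $B'$ moves each eigenvalue by $O_\prec(m^8/N)=o(\eta)$. So $\Phi(X_x)=0$ if condition 2 fails.

Under conditions 1 and 2, condition 3 fails with negligible probability. Indeed, sampling gives it for $X^\circ=X^0+B$ with error $O_\prec(m^{-1/2})$, because $X^\circ$ is independent of $S$. The Gram matrix has the same nonzero eigenvalues as $(N/m)\Pi_{SS}$. By tameness, removing $B$ changes this last matrix by $O_\prec(\rho m^3)$.

We may therefore restrict to $\mathcal G$ and condition on $(S,X^0)$.

**Step 2: parametrizing the invariant subspace.** Identify $Y\in\mathbb R^{S\times q}$ with an $N\times q$ matrix that vanishes outside $S$. For $|Y|\le m^6$, using the eigenpairs of $X^0$, put
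$$M(Y)=\Lambda+N^{-1/2}(U^0)^TY,\qquad W(Y)=\sqrt NU^0+\sum_{l\notin I}u_lu_l^TY\,(M(Y)-\lambda_l)^{-1}.$$
Testing against each eigenvector of $X^0$ shows that
$$X^0W+Y=WM.\tag9$$
Let $w(Y)$ be the restriction of $W(Y)$ to the rows in $S$, and let $w'(Y)$ be its differential. Delocalization and (2) give
$$\|M-\Lambda\|=o(\eta),\qquad W^TW=N(1+o(1)),\qquad\|w'(Y)\|\prec m\rho .$$
In particular $\|w'\|\le m^{-90}$ and $|w(Y)-w^0|\le m^{-84}$, so $w(Y)$ satisfies (7).

The map $Z(Y)=Y-B_xw(Y)$ is therefore injective, with Jacobian in $[1/2,2]$. By the contraction principle, $Z(Y)=z$ has a solution $Y(z)$ for every $|z|\le1$, and $Y(z)$ is $2$-Lipschitz.

Put $w=w(Y)$ and $w^+=(w^Tw)^{-1}w^T$. Define
$$\tilde B(Y)=Yw^++(Yw^+)^T-\tfrac12(w^+)^T(Y^Tw+w^TY)w^+,\qquad\tilde F(Y)=F(X^0+\tilde B(Y)).$$
We have $|\tilde B|\le m^7$. The function $\tilde F$ is bounded by $1$, is $N^C$-Lipschitz, and does not depend on $B$ or $x$.

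At $Y=Y(0)$, the matrix $w^TY=w^TB_xw$ is symmetric, so $\tilde Bw=Y=B_xw$. By (9), the matrices $X^0+\tilde B$ and $X_x$ preserve the range of $W$ and agree on it. Their eigenvalues there are those of $M$, which lie within $o(\eta)$ of those of $\Lambda$. So this range is the spectral subspace of $I$ for both matrices. Since $F$ is an observable,
$$F(X_x)=\tilde F(Y(0)).\tag{10}$$

**Step 3: a Kac–Rice formula.** Let $\sigma=N^{-C'}$, with $C'$ large in terms of $D$ and the Lipschitz exponent of $\tilde F$. Let $\gamma$ be the centered Gaussian density on $\mathbb R^{S\times q}$ with covariance $\sigma^2$ times the identity.

Define $\theta=\theta(Y)$ by $\theta_i=Y_i/m$ for $i\notin\mathfrak a$ and $\theta_i=0$ for $i\in\mathfrak a$. Let $\mathcal Y$ be the set of $Y$ with $|Y|\le m^6$ such that
$$w(Y)\text{ is }(\kappa,T)\text{-nonresonant},\qquad\max_i|\theta_i|\le m^{-0.49},\qquad|\theta^Tw(Y)|\le m^{0.1}.$$
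This set does not depend on $B$ or $x$.

We claim that, for each $x$ and outside a subset of $\mathcal G$ of negligible probability, $Y(z)\in\mathcal Y$ for all $|z|\le m\sigma$. The last two conditions follow from Hoeffding's inequality, because $Y_i(z)=(Bw^0)_i+O(m^{-80})$ for $i\notin\mathfrak a$, and $w^0$ is independent of $B$.

For the first condition, note that $W(Y(0))/\sqrt N$ is an eigenvector matrix of $X_x$ multiplied by a matrix with singular values $1+o(1)$. Also $X_x$ is independent of $S$. Lemma 5 and sampling show that $w(Y(0))$ is $(2\kappa,T)$-nonresonant. Moreover $|w(Y(z))-w(Y(0))|\le2m^{-89}\sigma\ll\kappa/T$. This proves the claim.

On this event, (10) and the change of variables $z=Z(Y)$ give
$$F(X_x)=\int_{\mathcal Y}\tilde F(Y)\,\gamma(Y-B_xw(Y))\det(1-B_xw'(Y))\,dY+O(N^{-D}).$$
The determinant is that of an operator on $\mathbb R^{S\times q}$. The integral is bounded by $1$ on all of $\mathcal G$.

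Let $p_Y(B')$ be the Taylor polynomial of degree $K$ at $0$ of $\Phi(X^0+B')\det(1-B'w'(Y))$. In a direction of norm at most $m^4$, the $j$-th derivative of the first factor is $O_\prec((\rho m^5)^j)$. The second factor is bounded by $2$ for complex $|B'|\le m^{80}$. So for a large fixed $K$ the Taylor error on $|B'|\le m^4$ is $O(N^{-D})$, and the coefficients of $p_Y$ are $O_\prec(1)$. We obtain $f(x)=g(x)+O(N^{-D})$ for $|x|\le m^3$, where
$$g(x)=\mathbb E\Big[1_{\mathcal G}\int_{\mathcal Y}\tilde F(Y)\,\mathbb E_B\big[p_Y(B_x)\,\gamma(Y-B_xw(Y))\big]\,dY\Big].$$

**Step 4: frequencies of $g$.** Insert the formula
$$\gamma(y)=(2\pi)^{-d}\int\exp\Big(-\langle\theta+\mathrm it,y\rangle+\frac{\sigma^2}2\langle\theta+\mathrm it,\theta+\mathrm it\rangle\Big)dt,$$
where the pairing is bilinear and $\theta=\theta(Y)$. Define $\theta_{ij}$ in the same way as $t_{ij}$. Since $\theta$ vanishes on $\mathfrak a$,
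$$\langle\theta+\mathrm it,B_xw\rangle=\sum_{\mathcal P}B_{ij}(\theta_{ij}+\mathrm it_{ij})+\mathrm i\langle t,\Delta_0w\rangle+\mathrm ix\omega,\qquad\omega=\frac12\sum_{i,j\in\mathfrak a}\Delta_{ij}t_{ij}.$$
Expanding $p_Y(B_x)$ in $x$ and the entries of $B$ gives
$$g(x)=\sum_{l\le K}x^l\int e^{\mathrm ix\omega}\,d\nu_l(\omega)$$
for complex measures $\nu_l$, which we now bound.

We have $|\theta_{ij}B_{ij}|\le m^{-0.48}$. Tilting by $e^{\theta_{ij}B_{ij}}$ therefore changes the law of $B_{ij}$ by a density $1+O(m^{-0.48})$. Symmetrizing the tilted characteristic function, and expanding the moment generating function, we get
$$\big|\mathbb Ee^{B_{ij}(\theta_{ij}+\mathrm it_{ij})}\big|\le\exp\big(\theta_{ij}^2/2+C|\theta_{ij}|^3+N^{-1}-\beta\|t_{ij}\|_\xi^2\big).$$
Each monomial involves at most $K$ entries, so the polynomial $p_Y$ costs only a factor $N^C$ in the product of these bounds. Also $\sum_{\mathcal P}|\theta_{ij}|^3\le m^{0.54}$ and $\langle\theta,Y\rangle=m|\theta|^2$. By (7),
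$$\sum_{\mathcal P}\theta_{ij}^2\le\sum_{i,j}(\theta_i\cdot w_j)^2+|\theta^Tw|^2\le m|\theta|^2+2m^{0.53}.$$
Thus the integrand defining $\nu_l$, in the variables $(Y,t)$, is bounded by
$$(2\pi)^{-d}\,e^{m^{0.55}}\,e^{-m|\theta|^2/2}\,e^{-\beta\mathcal E(t)-\sigma^2|t|^2/2}.$$
Integrate over $t$ by Lemma 8, and use $\int_{\mathcal Y}e^{-m|\theta|^2/2}dY\le N^C(2\pi m)^{d/2}$. The powers of $2\pi$ and $m$ cancel exactly. Hence
$$|\nu_l|(\mathbb R)\le e^m,\qquad|\nu_l|\{|\omega|>Cm^{-0.09}\}\le e^{-m^{0.7}}.$$

**Step 5: conclusion.** Let $g_0$ be the entire function obtained by restricting the $\nu_l$ to $|\omega|\le Cm^{-0.09}$. Then $f=g_0+O(N^{-D})$ on $[-m^3,m^3]$.

Consider $g_0(z)e^{-z^2/m^4}$. It is $O_\prec(1)$ on the real line: use $f\prec1$ for $|z|\le m^3$, and the Gaussian factor elsewhere. It is bounded by $e^{Cm^{1.91}}$ on $|\operatorname{Im}z|\le m^2$. By the three lines theorem it is $O_\prec(1)$ on $|\operatorname{Im}z|\le m^{0.09}$. Cauchy's estimate gives $g_0^{(j)}\prec m^{-0.09j}$ on $[-1,1]$ for each fixed $j$.

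Finally, $|f^{(k+1)}|\le N^{C_k}$ on $[-1,1]$, with $C_k$ independent of $D$. Comparing $k$-th finite differences of step $h=N^{-C_k-k}$ gives
$$|f^{(k)}(0)-g_0^{(k)}(0)|\le Ch^{-k}N^{-D}+CN^{-k}.$$
Take $D$ large. ∎

## 6. Sharp regularity

Let $G=\nabla^\alpha(F\Phi)$. For any $D$ there is a fixed $L$ such that
$$\mathbb E(X_{jk}-\nabla_{jk})G=\sum_{r=1}^{L-1}c_r^{jk}\,\mathbb E\nabla_{jk}^rG+O(N^{-D}).\tag{11}$$
The coefficients are bounded. For $j\ne k$ we have $c_1^{jk}=0$ and $c_2^{jk}=\mathbb E\xi^3/2$.

This is the cumulant expansion [KKP], applied to $g(x)=\mathbb E[G\mid X_{jk}=x]$. The expansion is exact for polynomials of degree less than $L$. By Taylor's theorem, its remainder is $O(\sup_{|x|\le m}|g^{(L)}(x)|)$ plus a negligible term. By Proposition 9 this is $O_\prec(N^{-c_0L})$.

**Proposition 10.** Let $F$ be an observable and $\mathfrak m=\mathbb E[|F|1_{\operatorname{gap}\ge\eta/2}]$. For every weight $\Phi$, every fixed $|\alpha|$ and every $D$,
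$$\mathbb E\nabla^\alpha(F\Phi)\prec\rho^{|\alpha|}\mathfrak m+N^{-D}.\tag{12}$$
If $\Phi$ is also tame of size $1$, there is a tensor field $\Theta$ of order six, tame of size $\eta^{-3}$ and vanishing on $\{\operatorname{gap}<\eta/2\}$, such that for all index pairs $e,f,g$,
$$\mathbb E\nabla_e\nabla_f\nabla_g(F\Phi)=\mathbb E[F\Theta_{efg}]+O_\prec(\rho^4\mathfrak m+N^{-D}).\tag{13}$$

*Proof.* Adding a small symmetric matrix of the form $P\Delta P$ to $X$ does not change $(\Pi,X\Pi)$. Hence $P(\nabla F)P=0$. Equivalently,
$$\nabla_{ab}F=\sum_{j,k}Q^{ab}_{jk}\nabla_{jk}F,\qquad Q^{ab}_{jk}=\delta_{aj}\delta_{bk}-P_{aj}P_{bk}=\Pi_{aj}\delta_{bk}+\delta_{aj}\Pi_{bk}-\Pi_{aj}\Pi_{bk}.$$
Also $\sum_{j,k}Q^{ab}_{jk}X_{jk}=(X\Pi)_{ab}$. The product rule now gives the exact identity
$$\nabla_{ab}(F\Phi)=F\,\mathcal D_{ab}\Phi+\sum_{j,k}(\nabla_{jk}-X_{jk})\big(F\Phi Q^{ab}_{jk}\big).$$
Put $R_{ab,cd}=Q^{ab}_{cd}+Q^{ab}_{dc}$. Apply $\nabla^\alpha$, commute it past $X_{jk}$, and take expectations:
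$$\begin{aligned}\mathbb E\nabla^\alpha\nabla_e(F\Phi)={}&\mathbb E\nabla^\alpha(F\mathcal D_e\Phi)-\sum_{f\in\alpha}\mathbb E\nabla^{\alpha\setminus f}(F\Phi R_{e,f})\\&+\sum_{j,k}\mathbb E(\nabla_{jk}-X_{jk})\nabla^\alpha\big(F\Phi Q^e_{jk}\big).\end{aligned}\tag{14}$$

The function $\Phi Q^{ab}_{jk}$ is a weight multiplied by $N^{-1}(\delta_{aj}+\delta_{bk})+N^{-2}$. These factors sum to $3$, and those with $j=k$ sum to $3/N$. The functions $\rho^{-1}\mathcal D_e\Phi$ and $\rho^{-2}\Phi R_{e,f}$ are weights.

Suppose that, for each $k$, derivatives of order $k$ satisfy $\mathbb E\nabla^\alpha(F\Phi)\prec a_k$ for all weights. By (11) and (14), those of order $k\ge1$ are then dominated by
$$\rho a_{k-1}+\rho^2a_{k-2}+N^{-1}a_k+\sum_{r=1}^La_{k+r}+N^{-D'}.\tag{15}$$
Here $a_{-1}=0$, the exponent $D'$ is arbitrary, and $L$ depends on $D'$.

We claim that $a_k=\rho^k\mathfrak m+N^{-c_0(\ell+k)}$ is a valid choice for every integer $\ell\ge0$. For $\ell=0$ this follows from Proposition 9. For $k=0$ and any $\ell$ it follows from the definition of a weight. To pass from $\ell$ to $\ell+1$, induct on $k$ in (15). Use the new bound in the first two terms and the old bound in the others, together with $\rho\le N^{-c_0}$. This proves the claim, and hence (12).

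By (11) and (12), the last sum in (14) is $O_\prec(\rho^{|\alpha|+2}\mathfrak m+N^{-D})$. Applying (14) three times gives (13) with
$$\Theta_{efg}=\mathcal D_e\mathcal D_f\mathcal D_g\Phi-R_{f,e}\mathcal D_g\Phi-\mathcal D_e(R_{g,f}\Phi)-\mathcal D_f(R_{g,e}\Phi).$$
Since $R$ is tame of size $N\le\eta^{-2}$, the field $\Theta$ is tame of size $\eta^{-3}$. ∎

## 7. Approximate rotation invariance

For $a<c$, let $A_{ac}=e_ae_c^T-e_ce_a^T$ and $L_{ac}F(V)=\frac d{ds}F(e^{sA_{ac}}V)|_{s=0}$. Put $\mathcal L=\sum_{a<c}L_{ac}^2$. Call a smooth $F:\mathcal V_n\to\mathbb R$ *polynomially smooth* if $|L_{e_1}\cdots L_{e_k}F|\le N^{C_k}$ for all $k\ge0$ and all pairs $e_i$.

**Proposition 11.** For $U$ as in Theorem 1, polynomially smooth $F$, and fixed $\varepsilon,D>0$,
$$|\mathbb EL_{ac}F(U)|\le N^{-1+\varepsilon}\,\mathbb E|F(U)|+N^{-D}.$$

*Proof.* By rescaling and averaging over signs, we may assume that $|F|\le1$ and that $F$ is even in each column. Put $\mathfrak m=\mathbb E|F(U)|$.

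**Step 1: a partition of unity.** Small gaps are too likely to discard. We instead add nearby eigenvalues to the set $I$.

Fix a large $D'$. By Lemmas 4 and 6 there are $K,A'$ such that the following holds with probability at least $1-N^{-D'}$. The matrix $X$ is regular, all gaps exceed $2N^{-A'}$, and $\lambda_{k+K}-\lambda_k>N^{-1/2-\delta/4}$ for all $k\le N-K$. Call this event $\Omega$.

List as $I_1,I_2,\dots$ the boundedly many subsets of $[N]$ that contain $k_1,\dots,k_n$ and lie in $\bigcup_l[k_l-K,k_l+K]$. Let $\varphi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty]$. Define
$$\omega_I=\varphi\Big(\sum_{i\in I,\,l\notin I}\frac{\eta^2}{(\lambda_i-\lambda_l)^2}\Big),\qquad\chi_p=\omega_{I_p}\prod_{p'<p}(1-\omega_{I_{p'}}),$$
$$\zeta_p=\prod_{i<j\in I_p}\big(1-\varphi(N^{A'}(\lambda_j-\lambda_i))\big).$$
The argument of $\varphi$ in $\omega_I$ equals $\frac{\eta^2}4\sum_{j,k}|\nabla_{jk}\Pi|^2$, which is tame of size $1$. Also $\omega_I$ vanishes when the gap of $I$ is below $\eta/2$. So, relative to $I_p$, the function $\chi_p$ is a weight and is tame of size $1$.

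The function $\zeta_pF(U)$ is an observable relative to $I_p$. Indeed, on its support the relevant eigenvalues are simple, and they are separated by $N^{-C}$ when the gap is at least $\eta/10$.

On $\Omega$, within $K$ steps on each side of each $k_l$, there is either an end of the spectrum or a gap of size at least $N^{-1/2-\delta/4}/K$. So some $I_p$ has gap at least $N^{\delta/2}\eta$, and then $\omega_{I_p}=1$ by (2). Thus $\sum_p\chi_p\zeta_p=1$ on $\Omega$.

**Step 2: the cumulant expansion.** Put $G(X)=\sum_p\chi_p\zeta_pF(U)$. Differentiate $G(e^{sA_{ac}}Xe^{-sA_{ac}})$ at $s=0$. The cutoffs depend only on eigenvalues, so
$$\Big(\sum_p\chi_p\zeta_p\Big)L_{ac}F(U)=\sum_b(X_{cb}\nabla_{ab}-X_{ab}\nabla_{cb})G .$$
Since derivatives commute, the right side equals
$$\sum_b\big[(X_{cb}-\nabla_{cb})\nabla_{ab}-(X_{ab}-\nabla_{ab})\nabla_{cb}\big]G .$$
For $D'$ large enough, (11) and (12) give
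$$\mathbb EL_{ac}F(U)=\frac{\mathbb E\xi^3}2\sum_b\mathbb E\big(\nabla_{cb}^2\nabla_{ab}-\nabla_{ab}^2\nabla_{cb}\big)G+O_\prec(N\rho^4\mathfrak m+N^{-D}).\tag{16}$$
The two diagonal terms are $O_\prec(\rho^2\mathfrak m+N^{-D})$ and have been absorbed in the error.

If $\mathbb E\xi^3=0$ we are done, because $N\rho^4=N^{-1+4\delta}$ and $\delta$ is arbitrary. In general, (12) and (16) give the preliminary bound
$$\mathbb EL_{ac}F(U)\prec N^{-1/2}\,\mathbb E|F(U)|+N^{-D}\tag{17}$$
for every fixed $n$ and every polynomially smooth $F$.

**Step 3: cubic sums.** We show that for all $i,j,k$, not necessarily distinct,
$$f_1:=\sum_bu_i(b)\prec1,\qquad f_3:=N\sum_bu_i(b)u_j(b)u_k(b)\prec1.\tag{18}$$
Regard these as functions of the frame formed by the distinct eigenvectors involved. We have
$$\sum_{a<c}A_{ac}^2=-(N-1),\qquad\sum_{a<c}(A_{ac}u)(b)\,(A_{ac}v)(b)=\langle u,v\rangle-u(b)v(b).$$
Therefore $\mathcal Lf_1=-(N-1)f_1$ and
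$$\mathcal Lf_3=-3(N+1)f_3+2N\sum_b\big(\delta_{ij}u_k(b)+\delta_{ik}u_j(b)+\delta_{jk}u_i(b)\big).$$

For either function $f$, delocalization gives $L_{ac}f\prec N^{-1/2}$. Applying (17) to $L_{ac}f^{2p}$ and summing over $a<c$ gives $\mathbb E\mathcal Lf^{2p}\prec N\mathbb E|f|^{2p-1}+1$. On the other hand,
$$\mathcal Lf^{2p}=2pf^{2p-1}\mathcal Lf+2p(2p-1)f^{2p-2}\sum_{a<c}(L_{ac}f)^2.$$
First for $f_1$, and then for $f_3$ using the result for $f_1$, we obtain
$$\mathbb Ef^{2p}\prec\mathbb E|f|^{2p-1}+\mathbb Ef^{2p-2}+1.$$
By Hölder's inequality $\mathbb Ef^{2p}\prec1$ for every $p$. This proves (18).

**Step 4: the third-order terms.** Apply (13) to each summand of $G$. Expand $\Theta_{cb,cb,ab}$ in the eigenbasis. The three eigenvector factors at $c,c,a$ contribute $O_\prec(N^{-3/2})$. By (18), the three factors at $b$ sum over $b$ to $O_\prec(N^{-1})$. Thus
$$\sum_b\Theta_{cb,cb,ab}\prec N^{-5/2}|\Theta|_*\prec N^{-5/2}\eta^{-3}=N^{-1+3\delta}.$$
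The same holds with $a$ and $c$ exchanged. So the right side of (16) is $O_\prec(N^{-1+4\delta}\mathfrak m+N^{-D})$. Since $\delta$ and $D$ are arbitrary, the proposition follows. ∎

## 8. Proofs of the main results

Let $P_t=e^{t\mathcal L}$. We lift functions on $\mathcal V_n$ to $SO(N)$. There $\mathcal L$ is the Laplacian of a bi-invariant metric with Ricci curvature $(N-2)/2$, and $|\operatorname{grad}F|^2=\sum_{a<c}(L_{ac}F)^2$. We use the Bakry–Émery bounds [BGL]
$$\|\operatorname{grad}P_tF\|_\infty\le t^{-1/2}\|F\|_\infty,\qquad\|\operatorname{grad}P_tF\|_\infty\le e^{-(N-2)t/2}\|\operatorname{grad}F\|_\infty,\tag{19}$$
and Hamilton's estimate [H]: if $0<F\le1$, then
$$t\,|\operatorname{grad}P_tF|^2\le(P_tF)^2\log(1/P_tF).\tag{20}$$

**Proof of Theorem 1.** Since $D$ is arbitrary, we may replace $F$ by $(F+2N^{-D})/2$ and assume $N^{-D}\le F\le1$. Put $F_t=P_tF$ and $y(t)=\mathbb EF_t(U)$.

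Brownian motion with generator $\mathcal L$ has mean squared Frobenius displacement at most $2N^2t$. So there is $t_0=N^{-C}$ with $\|F_{t_0}-F\|_\infty\le N^{-D-1}$. At $t_1=(\log N)^2/N$, the second bound in (19) shows that $F_{t_1}-\int F\,d\mu$ is uniformly negligible.

The operators $L_{ac}$ commute with $P_t$. By the first bound in (19), the functions $L_{ac}F_t$ are therefore polynomially smooth, uniformly for $t\ge t_0$. Proposition 11 and Cauchy–Schwarz give
$$|y'(t)|\le\sum_{a<c}\big|\mathbb EL_{ac}(L_{ac}F_t)(U)\big|\le N^{\varepsilon/2}\,\mathbb E|\operatorname{grad}F_t|(U)+N^{-D}.$$
By (20) and $F_t\ge N^{-D}$,
$$|y'(t)|\le\Big(N^{\varepsilon/2}\sqrt{\frac{D\log N}t}+1\Big)y(t).$$
Integrating from $t_0$ to $t_1$ gives
$$|\log y(t_1)-\log y(t_0)|\le CN^{-1/2+\varepsilon/2}(\log N)^{3/2}.$$
This proves (1).

Now suppose the entries have densities of bounded variation. Conjugation by $e^{sA_{ac}}$ preserves Lebesgue measure on symmetric matrices. It moves $O(N)$ entries, each with a velocity that is linear in at most two other entries. So the derivative of the density of $X$ along this flow is a measure of mass $O(N)$. Hence $|\mathbb EL_{ac}G(U)|\le CN\|G\|_\infty$ for smooth $G$.

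For continuous $F:\mathcal V_n\to[0,1]$, (19) then gives $|\frac d{dt}\mathbb EP_tF(U)|\le CN^3t^{-1/2}$. So $|\mathbb EF(U)-\mathbb EP_{t_0}F(U)|\le N^{-D-1}$ for some $t_0=N^{-C}$ independent of $F$. The function $P_{t_0}F$ has the same $\mu$-integral as $F$ and a polynomial Lipschitz constant. Thus (1) holds for all continuous $F$. Approximation in $L^1(\mu+\operatorname{Law}(U))$ extends it to Borel $F$. ∎

**Proof of Corollary 2.** For a closed set $E\subset\mathcal V_n$, apply (1) to $F=(1-N^A\operatorname{dist}(\cdot,E))_+$. This gives
$$\mathbb P(U\in E)\le\mu\{\operatorname{dist}(\cdot,E)\le N^{-A}\}+2N^{-1/2+\varepsilon}.$$
By Strassen's theorem [S], these inequalities imply the existence of the coupling. ∎

**Proof of Corollary 3.** Let $E$ be a finite union of intervals, bounded below for the first process and bounded for the second. Let $p_N$ be the probability that a standard Gaussian, rescaled in the same way as $z_{ik}$, lies in $E$. Then $|J|p_N\to\nu(E)$, where $\nu$ is the stated intensity.

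Fix $r$, and take $r$ distinct pairs in $J$. They involve at most $r$ eigenvectors. Under Haar measure, the corresponding $z_{ik}$ are distributed as distinct entries of the $r\times r$ corner $Z$ of $\sqrt N$ times a Haar orthogonal matrix. The density of $Z$ is proportional to $\det(1-Z^TZ/N)^{(N-2r-1)/2}$ on $\|Z\|\le\sqrt N$. It is bounded, and it equals $1+o(1)$ times the standard Gaussian density uniformly on $|Z|\le\log N$. The remaining region has negligible probability.

Sandwich the indicator that all $r$ points lie in $E$ between $N^A$-Lipschitz functions, with $A$ large. Theorem 1 shows that this event has probability $(1+o(1))p_N^r+O(N^{-2r-1})$, uniformly in the pairs.

Since $|J|\le N^2$, the $r$-th factorial moment of the number of points in $E$ tends to $\nu(E)^r$. So this number is asymptotically Poisson, and its mean converges to $\nu(E)$. Kallenberg's criterion gives convergence of the point processes. The choices $E=(x,\infty)$ and $E=[0,x]$ give the laws of the maximum and the minimum. ∎
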